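# The separatrices of the standard map and the Hénon map are transversal for every parameter value

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every positive value of its parameter the Chirikov standard map has exactly two primary homoclinic orbits, and that both are transversal. We give an explicit lower bound for the splitting, valid for all parameters and of the exact order of Lazutkin's formula. We also prove transversality at all parameter values for two classes of generalized standard maps. One of them contains the area-preserving Hénon map, which proves the Devaney–Nitecki conjecture for the primary orbits. For that class we also show that the Fontich–Simó exponent is exact. The proofs use no inner equation, complex matching or computer assistance.

## 1. Introduction

A generalized standard map is $(x,y)\mapsto(x+y+F(x),\,y+F(x))$. Its orbits are the solutions of
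$$\Delta x_n:=x_{n+1}-2x_n+x_{n-1}=F(x_n),\qquad y_n=x_n-x_{n-1}.$$
If $F(0)=0$ and $F'(0)=\varepsilon=4\sinh^2(h/2)$ with $h>0$, the origin is a saddle with multipliers $e^{\pm h}$. The basic questions are whether its separatrices cross transversally, and by how much.

### Previous results

*Small $h$.* Fontich and Simó [FS] proved a general exponentially small upper bound. For the standard map $F=\varepsilon\sin x$, let $\Theta$ be the difference between the slopes $dy/dx$ of the stable and unstable separatrices at the primary homoclinic point on $x=\pi$. Lazutkin's formula [L], proved by Gelfreich [G], is
$$\Theta\sim\pi\omega_0\,h^{-2}e^{-\pi^2/h}\quad(h\to0),\qquad \omega_0=1118.82\ldots\tag{1}$$
Analogous formulas hold for the Hénon map [GB, GSa] and perturbed McMillan maps [MSS]. Baldomá and Martín [BM] developed the inner equation for polynomial and trigonometric generalized standard maps. That programme is continued in the preprint [BGM], whose full text I have not been able to consult. The inner-equation method applies only for sufficiently small $h$.

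*Away from $h=0$.* Transversality is known near the anti-integrable limit [AA] and in explicit parameter ranges [F]. For the Hénon map $x_{n+1}+x_{n-1}=a-x_n^2$, Devaney and Nitecki conjectured a transversal homoclinic point for all $a>-1$; see [DN, KS]. Kirchgraber and Stoffer [KS] reached $a\ge-0.866$ with computer assistance.

*All $h$.* Separatrices of entire maps never coincide [U]. Topological crossings, as in [D], give positive entropy [BW]. These facts do not exclude tangency along a primary orbit, and they do not count the primary orbits.

### Results

Call a homoclinic orbit of the standard map *primary* if $x_n$ increases from $0$ to $2\pi$. The decreasing ones are the images of these under $x\mapsto-x$. Orbits are counted up to a shift of $n$.

**Theorem A.** *For every $\varepsilon>0$ the standard map has exactly two primary homoclinic orbits. One has $x_0=\pi$, the other has $x_0+x_1=2\pi$, and both are transversal. Moreover*
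$$\Theta\ \ge\ \tfrac1{30}\,h^{-2}e^{-\pi^2/h}\qquad\text{for all }h>0.\tag{2}$$

By (1), the exponent and the power of $h$ in (2) are optimal as $h\to0$.

Let $\mathcal P$ be the set of entire functions with nonnegative Taylor coefficients at $0$.

**Theorem B.** *Let $\varepsilon>0$, and let $f$ be an odd entire function with*
$$f(1)=0,\qquad f'(u)=-\varepsilon+b(1-u^2),\qquad b\in\mathcal P,\quad b(0)=0.$$
*Then $\Delta u+f(u)=0$ has exactly two kinks, that is, nondecreasing solutions with limits $\pm1$ at $\pm\infty$. They are $u^0$, odd about $0$, and $u^{1/2}$, odd about $\frac12$. The operator $-\Delta-f'(u)$ on $\ell^2$ is invertible at both. It has exactly one negative eigenvalue at $u^0$ and is positive at $u^{1/2}$.*

The standard map is the case $x=\pi(1+u)$, $f=\frac\varepsilon\pi\sin\pi u$. Indeed $f'=-\varepsilon+2\varepsilon\cos^2\frac{\pi u}2$, and with $q=1-u^2$ Euler's products give
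$$\cos\frac{\pi u}2=\prod_{j=1,3,\dots}\Big(1-\frac1{j^2}+\frac q{j^2}\Big),\qquad \sin\frac{\pi u}2=\frac{\pi u}2\prod_{j=2,4,\dots}\Big(1-\frac1{j^2}+\frac q{j^2}\Big).\tag{3}$$
Theorem B also covers $f=\frac\varepsilon2(u-u^3)$. It thus establishes, for every coupling, the two-kink picture of the Frenkel–Kontorova and discrete $\phi^4$ chains described, for example, in [KW].

**Theorem C.** *Let $F(x)=\varepsilon x-g(x)$, with $\varepsilon>0$, $0\ne g\in\mathcal P$ and $g(0)=g'(0)=0$. Parametrize the right branch of the unstable manifold by*
$$X(t+h)-2X(t)+X(t-h)=F(X(t)),\qquad X(t)\sim e^t\quad(t\to-\infty).$$
*The equations $X(t+h)=X(t-h)$ and $X(t+h)=X(t)$ have smallest real roots $t_0$ and $t_{1/2}$ respectively. Both orbits $x_n=X(t_c+nh)$, $c\in\{0,\frac12\}$, are homoclinic and transversal.*

The Hénon map with $a>-1$ is, after a translation, the case $g=x^2$, $\varepsilon=2\sqrt{1+a}$. Theorem C also covers the main example of [BM], $F=\varepsilon(x-x^3)-\varepsilon^2x^7$, for all $\varepsilon>0$.

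Let $\omega(h)$ be the Lazutkin invariant of the orbit with $c=\frac12$. This is the determinant of the tangent vectors to the naturally parametrized separatrices.

**Theorem D.** *In Theorem C let $g=\varepsilon g_*$ with $g_*$ fixed. Let $|\operatorname{Im}t|<\rho$ be the maximal strip of analyticity of the positive even homoclinic solution $x_*$ of $\ddot x=x-g_*(x)$. Then $h\log|\omega(h)|\to-2\pi\rho$ as $h\to0$.*

This includes nonlinearities such as $g_*=e^{x^2}-1$, which lie outside the hypotheses of [BM]. Theorem D identifies the exponent only, not the prefactor. Some hypothesis on the nonlinearity is necessary in Theorems B and C, because there are integrable standard maps [S1].

### Method

Let $D$ be the Fourier multiplier $i\xi$ on $(-\pi,\pi)$. It commutes with $\Delta$. If it obeyed the Leibniz rule, $Dx$ would solve the variational equation and the separatrices would be tangent. We show that the homoclinic orbits lie in cones generated by binomial distributions, and that on these cones the failure of the Leibniz rule has a definite sign.

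The cones are lattice analogues of Schoenberg's Gaussian scale mixtures. Positivity was used earlier, for inner equations, to show that Stokes constants do not vanish [S2, GSa]. The monotone iteration, sweeping and Nehari arguments below are classical.

We use two standard facts about $L=-\Delta+F'(x)$ along a homoclinic or heteroclinic orbit.

**(L1)** The orbit is transversal if and only if $L$ has no kernel in $\ell^2$. Indeed, a common tangent vector is a solution of the variational equation that decays at both ends.

**(L2)** Suppose $z>0$ and $Lz>0$ on a half-line $J$, and $z=0$ at the adjacent site. Then $\langle Lw,w\rangle>0$ for every nonzero $w\in\ell^2$ supported in $J$. This follows by summing $2w_nw_{n+1}\le\frac{z_{n+1}}{z_n}w_n^2+\frac{z_n}{z_{n+1}}w_{n+1}^2$.

## 2. Binomial cones

Sequences are real and live on $\mathbb L=\mathbb Z$ or $\mathbb Z+\frac12$. The operators
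$$\nabla w(n)=w(n+\tfrac12)-w(n-\tfrac12),\qquad Aw(n)=\tfrac12\big(w(n+\tfrac12)+w(n-\tfrac12)\big)$$
exchange the two lattices, and $\Delta=\nabla^2=4(A^2-1)$. Put $\hat w(\xi)=\sum w(n)e^{-in\xi}$. For $0\le N\in\mathbb L$ let
$$B_N(n)=2^{-2N}\binom{2N}{N+n},\qquad n\in\mathbb L.$$
Then
$$\hat B_N=\cos^{2N}(\xi/2),\qquad AB_N=B_{N+1/2},\qquad-\nabla B_N=\tfrac{4}{2N+1}\,nB_{N+1/2}.\tag{4}$$

On each lattice, let $\mathcal E$ and $\mathcal O$ be the closures under pointwise convergence of the convex cones generated by the $B_N$ and by the $nB_N$ respectively.

For fixed $n,n'$ we have $B_N(n)/B_N(n')\to1$ as $N\to\infty$. A diagonal argument therefore shows that $\mathcal E$ consists of the pointwise convergent sums $a_\infty+\sum a_NB_N$ with nonnegative coefficients, and that $\mathcal O=n\mathcal E$. The coefficient $a_\infty$ vanishes for elements of $\mathcal E$ that tend to $0$, and for bounded elements of $\mathcal O$. Elements of $\mathcal E$ are even, nonnegative and nonincreasing in $|n|$.

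**Lemma 1.**

(a) $\mathcal E\cdot\mathcal E\subset\mathcal E$ and $\mathcal E\cdot\mathcal O\subset\mathcal O$.

(b) $A\mathcal E\subset\mathcal E$, $A\mathcal O\subset\mathcal O$ and $-\nabla\mathcal E\subset\mathcal O$. Each $o\in\mathcal O\cap\ell^1$ equals $-\nabla e$ for some $e\in\mathcal E$ that tends to $0$.

(c) $(\varepsilon-\Delta)^{-1}$ preserves the bounded elements of each cone.

(d) If $u$ is odd and bounded and $\nabla u\in\mathcal E$, then $u\in\mathcal O$.

(e) If $e\in\mathcal E\cap\ell^1$ and $o\in\mathcal O\cap\ell^1$ are nonzero, then $\hat e>0$ and $i\hat o>0$ on $(0,\pi)$.

*Proof.* (a) Put $\tilde B_N=1/((N-n)!(N+n)!)$, a positive multiple of $B_N$. Vandermonde's identity $\sum_K\binom{N-n}{K-n}\binom{M+n}{M-K}=\binom{M+N}{M-n}$ can be written as
$$(M+N)!\,\tilde B_M\tilde B_N=\sum_{K\in\mathbb L,\ 0\le K\le\min(M,N)}\frac{\tilde B_K}{(M-K)!\,(N-K)!}.$$

(b) and (e) follow from (4) by termwise summation. In (b), take $e(m)=\sum_{n>m}o(n)$.

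(c) Use $(\varepsilon-\Delta)^{-1}=\sum_{j\ge0}4^j(\varepsilon+4)^{-j-1}A^{2j}$.

(d) We have $u-A^{2j}u=\frac14\sum_{i<j}A^{2i}(-\nabla\nabla u)\in\mathcal O$. The sequence $A^{2j}u$ is odd. Its gradient $B_j*\nabla u$ tends to $0$, because $\nabla u\in\ell^1$. Hence $A^{2j}u\to0$ pointwise. ∎

From now on $c\in\{0,\frac12\}$, and $\sigma_0=1$, $\sigma_{1/2}=-1$. Let $\mathcal E_c$ and $\mathcal O_c$ be the cones of sequences on $\mathbb Z$ obtained by moving the centre to $c$.

**Lemma 2.** *Let $Q\in\mathcal E_c\cap\ell^1$, and restrict $L=\varepsilon-\Delta-Q$ to the sequences that are even (respectively odd) about $c$. If this restriction has spectrum below $\varepsilon$, its lowest eigenvalue has an exponentially decaying eigenvector in $\mathcal E_c$ (respectively $\mathcal O_c$).*

*Proof.* The operator $M=\varepsilon+4-L=4A^2+Q$ is positive semidefinite, has essential spectrum $[0,4]$, and preserves both cones. On either parity class it acts as an irreducible nonnegative matrix on a half-line. Its top eigenvalue exceeds $4$, so it is isolated and simple, with an exponentially decaying eigenvector that is positive on that half-line. This eigenvector is the limit of $M^jw/\|M^jw\|_2$ for any nonzero generator $w$ of the cone. ∎

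To exclude asymmetric kinks we need cones of sequences centred between $0$ and $\frac12$. For $w$ on $\mathbb Z$, write
$$\operatorname{ev}_cw(n)=\tfrac12(w_n+w_{2c-n}),\qquad\operatorname{od}_cw(n)=\tfrac12(w_n-w_{2c-n}).$$
Define the convex sets
$$\begin{aligned}\mathcal C&=\{w\in[0,\infty)+\ell^1:\ \sigma_c\operatorname{od}_cw\in\mathcal O_c\text{ for both }c\},\\ \mathcal K&=\{u\in\operatorname{sgn}+\ell^1:\ -\sigma_c\operatorname{ev}_cu\in\mathcal E_c\text{ for both }c\}.\end{aligned}$$

**Lemma 3.**

(a) $\mathcal C=[0,\infty)+(\mathcal E_0\cap\ell^1)+(\mathcal E_{1/2}\cap\ell^1)$. If $w\in\mathcal C$, then $\operatorname{ev}_cw\in\mathcal E_c$. The cone $\mathcal C$ is closed under products, and $p(\mathcal C)\subset\mathcal C$ for $p\in\mathcal P$.

(b) Every $u\in\mathcal K$ is nondecreasing and satisfies $\operatorname{od}_cu\in\mathcal K\cap\mathcal O_c$ and $1-u^2\in\mathcal C$.

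*Proof.* (a) Let $w(n)=a+e_0(n)+e_1(n-\frac12)$ with $e_0,e_1$ even. Its even and odd parts about $0$ are $a+e_0+Ae_1$ and $-\frac12\nabla e_1$. Its recentred even and odd parts about $\frac12$ are $a+Ae_0+e_1$ and $\frac12\nabla e_0$. This proves the inclusion $\supset$.

Conversely, let $w\in\mathcal C$. By Lemma 1(b) there are $e_0,e_1\in\mathcal E$, tending to $0$, that reproduce both odd parts of $w$. The remainder is invariant under both reflections, so it is the constant $w(\infty)\ge0$. Since $e_0,e_1\ge0$, both are summable. The claim about even parts now follows from the formulas above.

Finally, $\operatorname{od}(ww')=\operatorname{ev}w\operatorname{od}w'+\operatorname{od}w\operatorname{ev}w'$ gives closure under products. Entire power series converge in the Banach algebra $\mathbb R+\ell^1$.

(b) For any $u$ on $\mathbb Z$,
$$\nabla u(m)=d_0(m)+d_1(m-\tfrac12),\qquad d_0(m)=2\operatorname{ev}_{1/2}u(m+\tfrac12),\quad d_1=-2\operatorname{ev}_0u.\tag{5}$$
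For $u\in\operatorname{sgn}+\ell^1$, membership in $\mathcal K$ means $d_0,d_1\in\mathcal E$. In particular $u\in\mathcal K$ is nondecreasing. If $u$ is odd about $c$, the condition says that the recentred $\nabla u$ lies in $\mathcal E$.

For $u\in\mathcal K$, the recentred gradient of $\operatorname{od}_cu$ is $d_0+Ad_1$ or $Ad_0+d_1$, which lies in $\mathcal E$. So $\operatorname{od}_cu\in\mathcal K$, and $\operatorname{od}_cu\in\mathcal O_c$ by Lemma 1(d). Lastly, $\operatorname{od}_c(1-u^2)=-2\operatorname{ev}_cu\operatorname{od}_cu\in\sigma_c\mathcal O_c$. ∎

## 3. The failure of the Leibniz rule

Let $BV$ be the algebra of sequences with $\nabla w\in\ell^1$. For $w\in BV$ and $0<|\xi|<\pi$, put $\hat w=\widehat{\nabla w}/(2i\sin\frac\xi2)$. This extends the transform on $\ell^1$, and $\hat w=O(1/|\xi|)$.

Define $Dw\in\ell^2$ by $\widehat{Dw}=i\xi\hat w$. The operator $D$ kills constants, commutes with $\Delta$, and is antisymmetric on $\ell^1$. By Parseval's identity, $\langle\Delta w,Dw\rangle=0$. Put
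$$\Gamma(w_1,w_2)=w_1Dw_2+w_2Dw_1-D(w_1w_2),$$
$$\Sigma=\{(\xi_0,\xi_1,\xi_2)\in(0,\pi)^3:\ \xi_0+\xi_1+\xi_2=2\pi\}.$$

**Lemma 4.** *For $v\in\ell^2(\mathbb Z)$ and $w_1,w_2\in BV(\mathbb Z)$,*
$$\langle v,\Gamma(w_1,w_2)\rangle=-\frac1\pi\operatorname{Im}\int_\Sigma\hat v(\xi_0)\hat w_1(\xi_1)\hat w_2(\xi_2)\,d\xi_1d\xi_2.\tag{6}$$

*Proof.* For finitely supported sequences, the left side is $(2\pi)^{-2}$ times the integral of $i(\xi_0+\xi_1+\xi_2)\hat v\hat w_1\hat w_2$ over the triples in $(-\pi,\pi)^3$ with sum in $2\pi\mathbb Z$. Sum $0$ contributes nothing. Sum $2\pi$ forces all three frequencies to be positive. Sum $-2\pi$ contributes the complex conjugate. This gives (6).

In general, replace $w_j$ by $w_j\chi(n/R)$, where $\chi$ is a smooth cutoff. The transforms of the gradients of $w_1$, $w_2$ and $w_1w_2$ then converge boundedly and pointwise for $\xi\ne0$. Hence $\Gamma$ converges in $\ell^2$.

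The integral of $1/(\xi_1\xi_2)$ over the slice of $\Sigma$ with fixed $\xi_0$ is $O(1+|\log(\pi-\xi_0)|)$, which is square integrable. So the right side converges by dominated convergence, and it is continuous in $v\in\ell^2$. ∎

Fix $c$. Call $w$ *positive even* if $e^{ic\xi}\hat w\ge0$ on $(0,\pi)$, and *positive odd* if $ie^{ic\xi}\hat w\ge0$ there. Suppose each of $v,w_1,w_2$ is of one of these types. Since $e^{-2\pi ic}=\sigma_c$, formula (6) gives
$$\sigma_c\langle v,\Gamma(w_1,w_2)\rangle=\pm\frac1\pi\int_\Sigma|\hat v\hat w_1\hat w_2|,\qquad\begin{cases}+&\text{if exactly one is odd,}\\-&\text{if all three are odd.}\end{cases}\tag{7}$$

For a fixed $u\in BV$ and an entire function $\varphi$, let $E[\varphi]=\varphi'(u)Du-D(\varphi(u))$ be the chain-rule defect. Writing $\varphi$ for $\varphi(u)$, we have
$$E[\varphi_1\varphi_2]=\varphi_1E[\varphi_2]+\varphi_2E[\varphi_1]+\Gamma(\varphi_1,\varphi_2).\tag{8}$$
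By induction, for any $w\in BV$,
$$kw^{k-1}Dw-D(w^k)=\sum_{j=1}^{k-1}w^{k-1-j}\,\Gamma(w,w^j).\tag{9}$$

We also record the convolution formula for an even $e$ and an odd $o$ on either lattice:
$$i\,\widehat{eo}(\xi)=\frac1{2\pi}\int_0^\pi i\hat o(\eta)\,\big[\hat e(\xi-\eta)-\hat e(\xi+\eta)\big]\,d\eta.\tag{10}$$
It holds if $e,o\in\ell^2$, or if $o\in BV$ and $e$ decays exponentially. It follows from $o(n)=\frac1\pi\int_0^\pi i\hat o(\eta)\sin n\eta\,d\eta$.

## 4. Proof of Theorem B

Write $q=1-u^2$ and $f(u)=uG(q)$, where $G=\sum_{k\ge1}G_kq^k$ is entire. Comparing coefficients in $f'$ gives $G_1=\varepsilon/2$ and $(2k+1)G_k\ge(2k+2)G_{k+1}$ for $k\ge1$. If some $G_k$ were negative, the later coefficients would be negative and would decay at most polynomially. This is impossible for an entire function.

So $G\in\mathcal P$. In particular $f>0$ on $(0,1)$, $f'(0)>0$, and $f(u)/u$ is strictly decreasing on $(0,1]$.

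Let $\Phi(u)=\varepsilon u+f(u)$ and $Tu=(\varepsilon-\Delta)^{-1}\Phi(u)$. We have $\Phi'=b(q)>0$ on $(-1,1)$, and the resolvent has kernel $e^{-h|n|}/(2\sinh h)$. Thus $T$ is an order-preserving map of the set of $[-1,1]$-valued sequences into itself, and its fixed points are the solutions in that set.

Applying $\nabla$ to $u=Tu$ shows that kinks are strictly increasing. They lie on the invariant manifolds of the saddles $\pm1$, so $1-|u_n|=O(e^{-h|n|})$.

### Step 1. $T$ preserves $\mathcal K$

Let $u\in\mathcal K$, $o=\operatorname{od}_cu$ and $e=\operatorname{ev}_cu$. Since $\Phi$ is odd,
$$\operatorname{ev}_c\Phi(u)=\tfrac12\big(\Phi(o+e)-\Phi(o-e)\big)=e\int_0^1\operatorname{ev}_c\Phi'(o+se)\,ds.$$
By Lemma 3, $o+se=(1-s)o+su\in\mathcal K$. Hence $\Phi'(o+se)\in\mathcal C$, and the integral lies in $\mathcal E_c$. Lemma 1(a),(c) give $-\sigma_c\operatorname{ev}_cTu\in\mathcal E_c$. Also $Tu\in\operatorname{sgn}+\ell^1$, because the kernel decays exponentially.

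### Step 2. There is a kink $u^c\in\mathcal K$ that is odd about $c$

On sequences odd about $c$, the map $T$ preserves the order of the restrictions to $n>c$. The iterates of $\operatorname{sgn}(n-c)\in\mathcal K$ therefore decrease on $n>c$ to a solution $u^c$, which is nondecreasing in $n$.

This solution is not zero. Take $z_n=\eta\sin(\pi(n-2)/R)$ for $2\le n\le R+2$, zero at the other sites $n>c$, and extend it oddly. For a large integer $R$ and small $\eta>0$ we have $\Delta z+f(z)\ge0$ on $n>c$. So $z$ stays below all the iterates there.

Consequently $u^c(+\infty)$ is a zero of $f$ in $(0,1]$, hence equals $1$. Thus $u^c$ is a kink. It lies in $\mathcal K$ because the cones are closed.

### Step 3. The chain-rule defect has a sign

Let $u=u^c$. By Lemma 3, $u\in\mathcal O_c$ and $q\in\mathcal E_c\cap\ell^1$. By (5), $ie^{ic\xi}\hat u>0$ on $(0,\pi)$.

Let $\mathcal F$ be the set of functions $p(1-u^2)$ and $u\,p(1-u^2)$ with $p\in\mathcal P$. By Lemma 1, evaluating these on $u$ gives positive even and positive odd sequences respectively.

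Call $w\in\ell^2$ *admissible* if $we$ is positive even for all $e\in\mathcal E_c$ and $wo$ is positive odd for all bounded $o\in\mathcal O_c$. Every $w\in\mathcal E_c\cap\ell^1$ is admissible.

**Lemma 5.** *If $w$ is admissible and $\varphi,\chi\in\mathcal F$ have opposite parities, then $\sigma_c\langle w\chi(u),E[\varphi]\rangle\ge0$.*

*Proof.* By linearity and convergence in $\ell^2$, it suffices to treat $\varphi=q^k$ and $\varphi=uq^k$. We have $E[1]=E[u]=0$. Next, $E[q]=-\Gamma(u,u)$, so the case $\varphi=q$ follows from (7) with three odd entries.

To pass from $\varphi$ to $\varphi q$, use
$$\langle w\chi,E[\varphi q]\rangle=\langle w\chi q,E[\varphi]\rangle+\langle w\chi\varphi,E[q]\rangle+\langle w\chi,\Gamma(\varphi,q)\rangle.$$
The first two terms have the required sign by induction. The third has exactly one odd entry, so (7) applies. ∎

### Step 4. Nondegeneracy

Let $L=-\Delta-f'(u)=\varepsilon-\Delta-b(q)$. Since $b(q)>0$, a wide tent function shows that $L$ has spectrum below $\varepsilon$. By Lemma 2, its positive ground state $v$ lies in $\mathcal E_c\cap\ell^1$. Let $\lambda$ be the eigenvalue.

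Applying $D$ to the equation gives $LDu=-E[f]$. Hence
$$\lambda\langle v,Du\rangle=-\langle v,E[f]\rangle.$$
Parseval's identity gives $\langle v,Du\rangle>0$. By Lemma 5, (8) and (7),
$$\sigma_c\langle v,E[f]\rangle\ \ge\ G_1\sigma_c\langle v,E[uq]\rangle\ \ge\ G_1\sigma_c\langle v,\Gamma(u,q)\rangle>0.$$
So $\lambda>0$ at $u^{1/2}$ and $\lambda<0$ at $u^0$.

At $u=u^0$ we have $u_0=0$ and $Lu=f(u)-uf'(u)>0$ on $n\ge1$. By (L2) and symmetry,
$$\langle Lw,w\rangle>0\quad\text{whenever }w_0=0,\ w\ne0.\tag{11}$$
Thus $\lambda$ is the only nonpositive eigenvalue at $u^0$. This proves the spectral assertions.

### Step 5. Every kink in $\mathcal K$ is symmetric

Suppose $u\in\mathcal K$ is a kink that is odd about neither $0$ nor $\frac12$. Since $\langle\Delta u,Du\rangle=0$ and $2uDu=\Gamma(u,u)-Dq$,
$$0=-2\langle f(u),Du\rangle=\langle G(q),Dq\rangle-\langle G(q),\Gamma(u,u)\rangle.\tag{12}$$

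By Lemmas 3(a) and 1(e), a nonzero $w\in\mathcal C\cap\ell^1$ satisfies
$$\hat w(\xi)\ne0,\qquad\arg\hat w(\xi)\in[-\xi/2,0]\qquad(0<\xi<\pi).$$
On $\Sigma$, a product of three such transforms has argument in $[-\pi,0]$. So (6) is nonnegative on $\mathcal C\cap\ell^1$. Pairing (9) with $q$ gives
$$(k+1)\langle q^k,Dq\rangle=\sum_{j=1}^{k-1}\langle q^{k-j},\Gamma(q,q^j)\rangle\ge0.$$
Hence $\langle G(q),Dq\rangle\ge0$.

By (5), $i\hat u=(\hat d_0+e^{-i\xi/2}\hat d_1)/(2\sin\frac\xi2)$. Both $d_0$ and $d_1$ are nonzero, so the argument of $i\hat u$ lies strictly between $-\xi/2$ and $0$. Therefore
$$-\langle G(q),\Gamma(u,u)\rangle=-\frac1\pi\operatorname{Im}\int_\Sigma\widehat{G(q)}(\xi_0)\,i\hat u(\xi_1)\,i\hat u(\xi_2)>0.$$
This contradicts (12).

### Step 6. A comparison principle

*If two kinks satisfy $w_0\le0\le\tilde w_0$, then $w\le\tilde w$.*

Suppose $t=\sup_{n\ge1}w_n/\tilde w_n>1$. The ratio tends to $1$, so the supremum is attained at some $n$. The sequence $t\tilde w-w$ vanishes at $n$ and is nonnegative at $n\pm1$. Hence
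$$0\le\Delta(t\tilde w-w)_n=f(t\tilde w_n)-tf(\tilde w_n)<0,$$
a contradiction. The sites $n<0$ are treated by reflection.

It follows that $u^0$ is the only kink vanishing at $0$. The same argument applies to two kinks odd about $\frac12$: if the supremum is attained at $n=1$, then $t\tilde w-w$ vanishes at $0$ as well. So $u^{1/2}$ is the only kink odd about $\frac12$.

### Step 7. There are no other kinks

Let $w$ be a kink that is not a translate of $u^0$. Translate it so that $w_0<0<w_1$. By Step 6, $w\le u^0$ and $u^{1/2}\le u^0$.

Both $u^0-w$ and $u^0-u^{1/2}$ are bounded above and below by positive multiples of $e^{-h|n|}$. The lower bounds follow from the fixed point equation and the resolvent kernel. The ground state $v$ at $u^0$ is $O(e^{-h|n|})$, since $\lambda<0$. Choosing first $\tau>0$ and then $\eta>0$ small, we obtain
$$w\ \le\ (1-\tau)u^0+\tau u^{1/2}\ \le\ z:=u^0-\eta v.$$
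For small $\eta$ we also have $-\Delta z-f(z)=\eta|\lambda|v+O(\eta^2v^2)\ge0$, so $Tz\le z$.

The set $\{u\in\mathcal K:w\le u\le z\}$ is therefore nonempty, convex and invariant under $T$. It is compact in the $\ell^1$ metric. By Schauder's theorem it contains a kink. That kink is negative at $0$, so by Steps 5 and 6 it is $u^{1/2}$. Hence $w\le u^{1/2}$.

The same argument applied to the kink $-w_{1-n}$ gives $w\ge u^{1/2}$. This proves Theorem B. ∎

## 5. Proof of Theorem A

By Theorem B and (L1), only (2) remains. Take $c=0$ and put
$$\psi=\tfrac\pi2u^0,\qquad S=\sin\psi,\qquad C=\cos\psi,\qquad\delta=\nabla\psi,\qquad w=D\psi.$$
Then $\Delta\psi=-\varepsilon SC$ and $Lw=-\varepsilon E[SC]$.

Since $\delta\in\mathcal E$ lives on $\mathbb Z+\frac12$, its transform is a nonnegative combination of odd powers of $\cos\frac\xi2$. So $\hat\delta$ is even, decreasing on $[0,2\pi]$, and nonpositive on $[\pi,2\pi]$.

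The function $\frac\xi2\cot\frac\xi2$ decreases, so $\hat w=\frac{\xi/2}{\sin(\xi/2)}\hat\delta$ is nonnegative and decreasing on $[0,\pi]$. It follows that $w$ is admissible. For the generators $B_N$ use positivity of convolutions, for $nB_N$ use (10), and then pass to sums by dominated convergence.

### Reduction to an integral

Let $\phi$ solve $L\phi=0$ and decay at $-\infty$. By (11) we may normalize $\phi_0=1$. The unstable and stable slopes are $1-\phi_{-1}$ and $1-\phi_1$, so $\Theta=\phi_{-1}-\phi_1$.

The sequence $\tilde\phi_n=\phi_{-|n|}$ satisfies $L\tilde\phi=-\Theta\mathbf 1_{\{0\}}$. Applying (11) to $w-w_0\tilde\phi$ gives $\Theta w_0^2\ge-\langle Lw,w\rangle$. By (3), (8) and Lemma 5,
$$\Theta w_0^2\ \ge\ \varepsilon\langle w,E[SC]\rangle\ \ge\ \varepsilon\langle w,\Gamma(S,C)\rangle.$$

To bound $w_0$, use Chebyshev's integral inequality:
$$\psi_1=\frac1\pi\int_0^\pi\frac{\sin\xi}\xi\,\hat w\,d\xi\ \ge\ \frac{w_0}\pi\int_0^\pi\frac{\sin\xi}{\xi}\,d\xi\ \ge\ \frac{w_0}2>0.$$
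Multiply the equation by $\psi_{n+1}-\psi_{n-1}$ and sum over $n\ge1$. By concavity of $\sin2\psi$ on $[0,\frac\pi2]$,
$$\psi_1^2=\varepsilon\sum_{n\ge0}\frac{\sin2\psi_n+\sin2\psi_{n+1}}2\,(\psi_{n+1}-\psi_n)\le\varepsilon.$$
Hence $w_0^2\le4\varepsilon$, and (7) gives
$$\Theta\ \ge\ \frac1{4\pi}\int_\Sigma\hat w(\xi_0)\,i\hat S(\xi_1)\,\hat C(\xi_2).\tag{13}$$

### Comparison with the pendulum separatrix

Let $\gamma(t)=\arctan\sinh ht$, so that $\gamma'=h\operatorname{sech}ht$ and $\sin\gamma=\tanh ht$.

**Lemma 6.** *The sequences $\psi-\gamma$ and $S-\sin\gamma$ on $\mathbb Z$ lie in $\mathcal O\cap\ell^1$.*

*Proof.* For fixed $n$ we have $B_N(n+1)/B_N(n)=1-(2n+1)/N+O(N^{-2})$. Thus, for $a\ge0$, normalized powers $B_N^{\lfloor aN\rfloor}$ converge pointwise to $e^{-an^2}$. So this Gaussian lies in $\mathcal E$ on both lattices.

For $0\le t\le\frac12$, the sequence $e^{-a(n-t)^2}$ is a positive multiple of
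$$e^{-a(1-2t)n^2}\,e^{-2at(n-1/2)^2}\in\mathcal C.$$
Taking even parts shows that $e^{-a(n-t)^2}+e^{-a(n+t)^2}\in\mathcal E$ on both lattices.

Let $Y(t)$ be $\operatorname{sech}ht$ or $\operatorname{sech}^2ht$. It is a product of factors $(1+\kappa t^2)^{-1}=\int_0^\infty e^{-s-\kappa st^2}ds$, hence a limit of mixtures of Gaussians. Therefore
$$Y_r(n):=\int_{-r}^rY(n+t)\,dt\ \in\ \mathcal E$$
for $0\le r\le\frac12$. The same holds for $\frac12\le r\le1$, because $Y_r=Y_{1-r}+2AY_{r-1/2}$.

In particular $\nabla\gamma\in\mathcal E$, so $\tilde u=\frac2\pi\gamma\in\mathcal K$ and $\sin\gamma\cos\gamma\in\mathcal O$. For $0<r\le1$ we also get
$$\frac1{\cosh^2hn+\sinh^2hr}=\frac h{\sinh2hr}\int_{-r}^r\operatorname{sech}^2h(n+t)\,dt\ \in\ \mathcal E.$$
Integrate the $r$-derivative of $\gamma(n+r)+\gamma(n-r)$ over $[0,1]$, and use $\varepsilon=\int_0^12h\sinh hr\,dr$. This gives
$$\Delta\gamma+\varepsilon\sin\gamma\cos\gamma=\sin\gamma\cos\gamma\int_0^1\frac{2h\sinh^3hr}{\cosh^2hn+\sinh^2hr}\,dr\ \in\ \mathcal O.$$
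Hence $T\tilde u-\tilde u\in\mathcal O$.

If $u,u'\in\mathcal K$ are odd and $u'-u\in\mathcal O$, then
$$Tu'-Tu=(\varepsilon-\Delta)^{-1}\Big[(u'-u)\int_0^1\Phi'\big((1-s)u+su'\big)\,ds\Big]\in\mathcal O.$$
So all increments of $T^j\tilde u$ lie in $\mathcal O$. These iterates increase on $n>0$ to an odd kink, which must be $u^0$. Thus $\psi-\gamma\in\mathcal O$.

Finally, $S-\sin\gamma=(\psi-\gamma)\int_0^1\cos((1-s)\gamma+s\psi)\,ds\in\mathcal O$ by (3). Both differences decay exponentially. ∎

### The estimate

Put $\beta=\pi/(2h)$. By Poisson summation, $i\hat\gamma$ and $i\,\widehat{\sin\gamma}$ have the form
$$\sum_{j\in\mathbb Z}\frac{H(\xi+2\pi j)}{\xi+2\pi j},\qquad H(\xi)=\frac\pi{\cosh\beta\xi}\ \text{ and }\ H(\xi)=\frac{\pi\xi}{h\sinh\beta\xi}\ \text{ respectively}.$$
Both functions $H$ are even, positive and decreasing on $(0,\infty)$. Ordered by $|\xi+2\pi j|$, the series alternates. For $0<\xi\le2\pi/3$ its sum is at least $\frac{H(\xi)}\xi-\frac{H(2\pi-\xi)}{2\pi-\xi}\ge\frac{H(\xi)}{2\xi}$. Lemmas 6 and 1(e) now give
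$$\hat w(\xi)\ge\frac\pi2e^{-\beta\xi},\qquad\hat\delta(\xi)\ge\frac{3\sqrt3}4e^{-\beta\xi},\qquad i\hat S(\xi)\ge\frac\pi he^{-\beta\xi}\qquad\Big(0<\xi\le\frac{2\pi}3\Big).\tag{14}$$

Next, $-\nabla C=2\tan(\delta/2)\,AS$. The Taylor coefficients of $\tan$ are nonnegative and $0<\delta<\pi$, so $-\nabla C-\delta\,AS\in\mathcal O\cap\ell^1$. By (10),
$$2\sin\tfrac\xi2\;\hat C(\xi)\ \ge\ \frac1{2\pi}\int_0^\pi\cos\tfrac\eta2\;i\hat S(\eta)\,\big[\hat\delta(\xi-\eta)-\hat\delta(\xi+\eta)\big]\,d\eta.$$
The integrand is nonnegative. For $2\pi/3\le\xi<\pi$, keep only $\pi/3\le\eta\le2\pi/3$. There $\hat\delta(\xi+\eta)\le0$, $\cos\frac\eta2\ge\frac12$ and $0\le\xi-\eta\le2\pi/3$. So (14) yields
$$\hat C(\xi)\ge\frac{\sqrt3\,\pi}{32h}\,e^{-\beta\xi}\qquad\Big(\frac{2\pi}3\le\xi<\pi\Big).$$

Restrict (13) to $\xi_0,\xi_1\le2\pi/3$. This triangle has area $\pi^2/18$, and on it $\xi_2\ge2\pi/3$. Therefore
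$$\Theta\ \ge\ \frac1{4\pi}\cdot\frac{\pi^2}{18}\cdot\frac\pi2\cdot\frac\pi h\cdot\frac{\sqrt3\,\pi}{32h}\,e^{-2\pi\beta}=\frac{\sqrt3\,\pi^4}{4608}\,h^{-2}e^{-\pi^2/h}.$$
The constant is $0.0366\ldots>1/30$. ∎

## 6. Proof of Theorem C

### A solution in $\mathcal E_c$

Put $\|x\|^2=\langle(\varepsilon-\Delta)x,x\rangle$ and $J(x)=\frac12\|x\|^2-\sum_n\int_0^{x_n}g$. For $0\ne x\in\mathcal E_c\cap\ell^2$, the function $t\mapsto J(tx)$ has a unique positive critical point, which is a nondegenerate maximum. Call the maximal value $m(x)$.

Take a minimizing sequence $x^{(j)}$ for $m$, scaled so that the maximum is at $t=1$. Then $\|x^{(j)}\|^2=\sum x^{(j)}g(x^{(j)})$. This bounds $\max x^{(j)}$ away from zero, and it gives $m(x^{(j)})\ge\|x^{(j)}\|^2/6$.

By monotonicity, $x^{(j)}_n=O((1+|n|)^{-1/2})$ uniformly in $j$. So a subsequence converges in $\ell^3$, and weakly in $\ell^2$, to a nonzero $x\in\mathcal E_c$. For each $t>0$ we have $J(tx)\le\liminf J(tx^{(j)})\le\inf m$. Thus $x$ minimizes $m$. Rescale it so that its maximum is at $t=1$.

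By Lemma 1, $y=(\varepsilon-\Delta)^{-1}g(x)\in\mathcal E_c$. Hence
$$0\le\frac d{ds}\Big|_{s=0^+}m\big(x+s(y-x)\big)=J'(x)(y-x)=-\|x-y\|^2.$$
So $x=y$ is a homoclinic orbit. It is positive and decays exponentially. It decreases strictly in $|n-c|$, since its binomial expansion has infinitely many nonzero terms.

### Transversality

Let $L=\varepsilon-\Delta-g'(x)$. Then $\langle Lx,x\rangle=\sum x\,(g(x)-xg'(x))<0$. With $w=-Dx$, which is positive odd, we have $Lw=E[g]$, where $E$ is now taken along $x$.

Suppose the restriction of $L$ to odd sequences has spectrum below $\varepsilon$. Let $\lambda$ be its lowest eigenvalue, with eigenvector $v\in\mathcal O_c\cap\ell^1$ from Lemma 2. Then $\lambda\langle v,w\rangle=\langle v,E[g]\rangle$ and $\langle v,w\rangle>0$.

By (9), $\langle v,E[g]\rangle$ is a nontrivial nonnegative combination of terms $\langle vx^i,\Gamma(x,x^j)\rangle$. Each has exactly one odd entry, so (7) gives
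$$\sigma_c\lambda>0.\tag{15}$$

If $c=0$, it follows that $L$ is positive on odd sequences. Equivalently, it is positive on all sequences vanishing at $0$. So it has at most one nonpositive eigenvalue. That eigenvalue is negative, because $\langle Lx,x\rangle<0$.

If $c=\frac12$, let $z_n=x_{n-1}-x_n$. Then $z_1=0$. For $n\ge2$ we have $z_n>0$ and, by strict convexity,
$$(Lz)_n=g(x_{n-1})-g(x_n)-g'(x_n)z_n>0.$$
By (L2) and symmetry, $L$ is positive on sequences vanishing at $0$ and $1$. Each parity class therefore has at most one nonpositive eigenvalue. The even one is negative because $\langle Lx,x\rangle<0$. An odd one cannot be zero, by (15).

In both cases $L$ has no kernel. Also, in both cases $L$ is positive on sequences supported in $n<0$.

### Identification of the orbit

We have $x_n=X(t+nh)$, where $t$ is a root of the relevant equation. The set of roots is closed and bounded below, so $t_c$ exists.

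Suppose $t>t_c$, and let $\tilde x_n=X(t_c+nh)$. This solution is even about $c$. It is positive, because for $n\le0$ the definition of $t_c$ gives $\tilde x_n>\tilde x_{n-2}>\cdots\to0$.

The difference $d=x-\tilde x$ is positive near $-\infty$. It is not positive everywhere, because $\sum(\tilde x\,g(x)-x\,g(\tilde x))=0$ and $g(s)/s$ increases strictly. By symmetry there is a first $k\le0$ with $d_k\le0$.

Convexity gives $Ld=g(x)-g(\tilde x)-g'(x)d\le0$. So $d'=d\,\mathbf 1_{n<k}$ satisfies
$$\langle Ld',d'\rangle=\langle Ld,d'\rangle+d_{k-1}d_k\le0.$$
But $d'$ is nonzero and supported in $n<0$, a contradiction. Hence $t=t_c$. ∎

## 7. Proof of Theorem D

The theorem of Fontich and Simó gives $\omega=O(e^{-2\pi\rho'/h})$ for each $\rho'<\rho$; see [FS] and [BM, §§1.1, 2.1]. We prove the matching lower bound. Take $c=\frac12$, and fix $k\ge2$ such that the coefficient of $x^k$ in $g_*$ is positive. Implied constants below do not depend on small $h$.

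### The continuum limit

Write $X=\sum_{j\ge1}a_je^{jt}$ with $a_1=1$. The divisors in the recursion for $a_j$, $j\ge2$, are $4\varepsilon^{-1}\sinh^2(jh/2)-1$. They are at least $j^2-1$ and tend to $j^2-1$. By majorants, $X$ converges to a translate of $x_*$ for small $|e^t|$.

Convergence of the central difference scheme over finite times extends this to a complex neighbourhood of any interval $0\le e^t\le R$. Hence $t_{1/2}$ converges to the maximum point of the limit.

Put $\phi_n=X'(t_{1/2}+nh)$ and $F_j(\kappa)=h\,|\widehat{x^j}(h\kappa)|$. It follows that
$$F_1(\kappa)\to\hat x_*(\kappa),\qquad\|x\|_2^2=O(1/h),\qquad(\phi_1-\phi_0)/h\to\ddot x_*(0)\ne0.$$
Each $F_j$ is nonincreasing on $[0,\pi/h]$. So the Fourier transform $\hat x_*$ is nonnegative and nonincreasing on $[0,\infty)$. It is also real analytic and nonzero, hence positive.

### Supermultiplicativity

For $e_1,e_2\in\mathcal E\cap\ell^1$ on $\mathbb Z+\frac12$ and $0<\xi<\pi$, we claim that
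$$\widehat{e_1e_2}(\xi)\ \ge\ \frac{\cos(\xi/2)}{2\pi}\int_0^\xi\hat e_1(\eta)\,\hat e_2(\xi-\eta)\,d\eta.\tag{16}$$
It suffices to treat generators, whose transforms are odd powers of $\cos\frac\xi2$. In the convolution integral over $(\xi-\pi,\xi+\pi)$, the integrand is negative only on $(\pi,\pi+\xi)$. For $0<\eta<\xi$, its absolute value at $\pi+\xi-\eta$ is at most
$$\tan\tfrac\eta2\,\tan\tfrac{\xi-\eta}2\ \le\ 1-\cos\tfrac\xi2$$
times its value at $\eta$. This proves (16).

For arguments in $[1,\frac{3\pi}{4h}]$, inequality (16) and monotonicity give
$$F_{j+1}(\kappa)\gtrsim F_j(\kappa),\qquad F_2(\kappa_1+\kappa_2+1)\gtrsim F_1(\kappa_1+1)\,F_1(\kappa_2+1).$$
The Fourier transform of the equation gives $(1+\kappa^2)F_1(\kappa)\gtrsim F_k(\kappa)$.

Hence there is a constant $a>0$ such that $Z(\kappa)=a\kappa^{-2}F_1(\kappa+1)$ satisfies
$$Z(\kappa_1+\kappa_2)\ge Z(\kappa_1)Z(\kappa_2)$$
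whenever $1\le\kappa_1\le\kappa_2\le2\kappa_1$ and $h(\kappa_1+\kappa_2+1)\le3\pi/4$. Splitting $j=\lfloor j/2\rfloor+\lceil j/2\rceil$ gives $Z(j\kappa_0)\ge Z(\kappa_0)^j$ in this range.

Let $\rho'>\rho$. There is $\kappa_0\ge1$ with $a\kappa_0^{-2}\hat x_*(\kappa_0+1)>e^{-\rho'\kappa_0}$, since otherwise $x_*$ would be analytic in $|\operatorname{Im}t|<\rho'$. For small $h$ we then have $Z(\kappa_0)>e^{-\rho'\kappa_0}$. Monotonicity of $F_1$ yields
$$F_{k-1}(\kappa)\gtrsim F_1(\kappa)\gtrsim e^{-\rho'\kappa}\qquad(1\le\kappa\le0.7\pi/h).\tag{17}$$

### Conclusion

Let $w=-Dx$. The recentred transform of each $x^i$, $i\ge1$, decreases on $[0,2\pi]$. So $wx^i$ is positive odd by (10).

Expand $\langle Lw,w\rangle=\langle w,E[g]\rangle$ using (9). By (7), every term is nonpositive. Keep only $\langle w,\Gamma(x,x^{k-1})\rangle$, and only the part of $\Sigma$ where all $\xi_j\le0.7\pi$. This part has positive area, and on it all $\xi_j\ge0.6\pi$. By (17),
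$$-\langle Lw,w\rangle\gtrsim\varepsilon h^{-3}e^{-2\pi\rho'/h}.$$

Since $L$ is positive on sequences supported in $n<0$, we have $\phi_0\ne0$. Put $\theta=-(\phi_0+\phi_1)/\phi_0$. Let $\tilde\phi$ be the sequence that is odd about $\frac12$ and equals $\phi/\phi_0$ on $n\le0$. Then $L\tilde\phi$ is supported on $\{0,1\}$, and $\langle L\tilde\phi,\tilde\phi\rangle=-2\theta$.

The sequence $w-w_0\tilde\phi$ vanishes at $0$ and $1$, so its quadratic form is nonnegative. This gives $2\theta w_0^2\ge-\langle Lw,w\rangle$. As $w_0^2\le\pi^2\|x\|_2^2=O(1/h)$, we obtain $\theta\gtrsim e^{-2\pi\rho'/h}$.

By reversibility, the tangent to the stable separatrix is $-\phi_{1-n}$. Therefore
$$|\omega|=|\phi_1^2-\phi_0^2|=(\phi_1-\phi_0)^2\,\frac\theta{2+\theta}\ \gtrsim\ h^2e^{-2\pi\rho'/h}.$$
Letting $\rho'\downarrow\rho$ completes the proof. ∎
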